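\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\udim}{\overline{\dim}}
\newcommand{\ldim}{\underline{\dim}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\md}{\mathcal{D}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\bbn}{\mathbb{N}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title{The modified multifractal formalism for self-similar measures without separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\textbf{Abstract}.

Shmerkin proved that certain overlapping self-similar measures with integer base and digits satisfy the multifractal formalism once the ends of the support are removed. We remove the arithmetic hypothesis, and assume no separation in its place. For a class of measures which contains all unbiased Bernoulli convolutions we show that the $L^q$-spectrum exists for every real $q$, and that the modified formalism holds at every local dimension, except possibly those strictly between the two slopes at a corner $q\notin(0,1)$. On the increasing part of the spectrum the result holds for every self-similar measure in any dimension. The exception is necessary, both for $q>1$ and for $q<0$. In particular, the formalism fails on the increasing part for almost every small perturbation of the digits of the $3$-fold convolution of the Cantor measure.

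\section{Introduction and statement of results}

Let $\mu$ be a compactly supported finite measure on $\bbr^D$. We write $\ldim\mu(x)$ and $\udim\mu(x)$ for the lower and upper limits of $\log\mu(B(x,r))/\log r$ as $r\to0$, and $\dim\mu(x)$ for the limit when there is one. The multifractal spectrum is
\[
f_H(\alpha)=\dim_H\{x\in\supp\mu:\dim\mu(x)=\alpha\},
\]
with $\dim_H\varnothing=-\infty$. The $L^q$-spectrum is
\[
\tau(q)=\liminf_{r\to0}\frac{\log S_r(q)}{\log r},\qquad S_r(q)=\sup\sum_i\mu(B(x_i,r))^q,
\]
where the supremum is over disjoint balls centered in $\supp\mu$. We say that $\tau(q)$ \emph{exists} if the lower limit is a limit. The multifractal formalism holds at $\alpha$ if $f_H(\alpha)$ equals the Legendre transform $\tau^*(\alpha)=\inf_q\,(q\alpha-\tau(q))$.

For self-similar measures under the open set condition the formalism holds everywhere \cite{AP,CM}. With overlaps it may fail, as Hu and Lau \cite{HL} found for the $3$-fold convolution of the Cantor measure. Shmerkin \cite{S05} considered the \emph{lattice systems}
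\begin{equation}\label{eq:lattice}
x\mapsto (x+i)/d\quad(0\le i\le m),\qquad m\ge d\ge3,\qquad p_0,p_m\le p_i\quad(0<i<m),
\end{equation}
where $p_i$ is the weight of the $i$-th map. For $m<2d-2$ he proved that the formalism is restored by restricting $\mu$ to a closed interval inside the support (see also \cite{FLW}). He conjectured that the same is true whenever the support is an interval.

Later work has mostly relied on separation. Under the weak separation condition, Feng and Lau \cite{FL} proved the formalism for the restriction of $\mu$ to a suitable ball; refinements are in \cite{HHS,R1,R2}. The increasing part of the spectrum was settled by Feng \cite{F12} under asymptotically weak separation. Barral and Feng \cite{BF} treated the range $0<q\le1$ for dimensionally regular systems. For exponentially separated systems on the line they obtained the whole increasing part except for one interval, which they left undecided. In the absence of separation we know of two general results: $\tau(q)$ exists for $q>0$ (Peres and Solomyak \cite{PS}), and the formalism holds at $\tau'(q)$ if $q\ge1$ and the derivative exists (Feng \cite{F07}). For $q<0$ even the existence of $\tau(q)$ appears to have been unknown beyond weak separation; see \cite{R2}.

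We now fix notation. Let $\ma=\{0,\ldots,m\}$, and let $\phi_i$ $(i\in\ma)$ be contracting similarities of $\bbr^D$ with ratios $r_i$ and positive weights $p_i$. Let $\mu=\sum p_i\,\phi_i\mu$ be the self-similar measure. For a word $\sigma$ we denote by $\phi_\sigma$, $r_\sigma$, $p_\sigma$ the corresponding composition and products. We write $\nu$ for the Bernoulli measure on $\ma^\bbn$, $T$ for the shift and $\pi$ for the coding map, so that $\mu=\pi\nu$. Let $W_r$ be the set of words $\sigma$ with $r_\sigma\le r$ having no proper prefix with this property. If $r\ge1$, then $W_r$ consists of the empty word.

Since $\mu(B(x,r))\ge cr^C$ on the support, $\tau$ is a finite concave function with bounded slopes. We call the open interval
\[
G_q=(\tau'(q+),\tau'(q-))
\]
the \emph{gap} at $q$. It is empty unless $\tau$ has a corner at $q$.

\begin{theorem}\label{theo:general}
Let $\mu$ be any self-similar measure on $\bbr^D$. Then $f_H(\alpha)=\tau^*(\alpha)$ for every $\alpha\in[\tau'(+\infty),\tau'(0+)]$ which does not lie in a gap $G_q$ with $q\ge1$.
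\end{theorem}

For negative $q$ we work on the line, with a geometric version of the condition on the weights in (\ref{eq:lattice}).

\begin{definition}
A system of increasing similarities of $\bbr$ is \emph{overlapping} if $\bigcup_i\phi_i((0,1))=(0,1)$, the only map fixing $0$ is $\phi_0$, and the only map fixing $1$ is $\phi_m$. The local dimensions at $0$ and $1$ are then
\[
\alpha_0=\log p_0/\log r_0,\qquad \alpha_1=\log p_m/\log r_m.
\]
The system is \emph{regular} if there is $c>0$ such that, whenever $e\in\{0,1\}$ and $z=\phi_i(e)\in(0,1)$,
\begin{equation}\label{eq:regular}
\sum\{p_\sigma:\sigma\in W_r,\ \phi_\sigma^{-1}z\in[c,1-c]\}\ge c\,r^{\alpha_e}\qquad(0<r\le1).
\end{equation}
\end{definition}

Up to an affine change of coordinates, this class contains the lattice systems. It also contains every overlapping system with equal ratios and $p_0=p_m\le p_i$, and hence the unbiased Bernoulli convolution for every $\lambda\in(1/2,1)$. See Lemma \ref{lemma:criteria}.

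\begin{theorem}\label{theo:modified}
Let $\mu$ come from a regular overlapping system. There is $\delta>0$ such that the following holds for every closed interval $K$ with $[\delta,1-\delta]\subset K\subset(0,1)$.
\begin{enumerate}
\item The $L^q$-spectrum $\hat\tau(q)$ of $\mu|_K$ exists for all $q\in\bbr$ and does not depend on $K$.
\item $\tau(q)$ exists for all $q$. It equals $\hat\tau(q)$ for $q\ge0$, and $\min\{\hat\tau(q),\alpha_0q,\alpha_1q\}$ for $q<0$.
\item The multifractal spectrum of $\mu|_K$ is $\hat f_H(\alpha)=\dim_H\{x\in(0,1):\dim\mu(x)=\alpha\}$, and
\[
\hat f_H(\alpha)=\hat\tau^*(\alpha)
\]
for every $\alpha$ which does not lie in a gap of $\hat\tau$ at some $q\le0$ or $q\ge1$.
\item For the lattice systems (\ref{eq:lattice}), with any $m\ge d$, this equality holds for all $\alpha$.
\end{enumerate}
\end{theorem}

Thus $\hat\tau^*$ is always the least concave majorant of $\hat f_H$, and the modified formalism holds everywhere if and only if $\hat f_H$ is concave. The smallest and the largest interior local dimensions are always attained. Item 4 contains the formalism of \cite{S05}. It is close to results in \cite{FL,HHS,R2}, and we claim no novelty for it.

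One would like to remove the gaps from these theorems. This is impossible, on either side of the spectrum. Given $\lambda$ and the weights, let $\tau_0(q)=\log(\sum_ip_i^q)/\log\lambda$.

\begin{theorem}\label{theo:left}
Let $0<\lambda<1/2$ and suppose that $\tau_0'(2)<1<\tau_0'(1)$. Let $q_0>1$ solve $\tau_0(q_0)=q_0-1$. For almost every $(t_0,\ldots,t_m)$, the measure given by the maps $\lambda x+t_i$ has the gap $G_{q_0}=(\tau_0'(q_0),1)$, and
\[
f_H(\alpha)=\tau_0^*(\alpha)<\tau^*(\alpha)\qquad\text{for all }\alpha\in G_{q_0}\text{ with }\alpha\ge\tau_0'(2).
\]
If $\sum p_i^2\ge\lambda$, this holds on the whole gap.
\end{theorem}

The gap here is the interval left undecided in \cite{BF}. We know of no earlier self-similar measure for which the formalism fails on the increasing part of the spectrum. Section 4 gives regular overlapping examples.

\begin{theorem}\label{theo:right}
For almost every $\lambda\in(1/2,(\sqrt5-1)/2)$, the unbiased Bernoulli convolution satisfies $\hat f_H(\alpha)<\hat\tau^*(\alpha)$ for all $\alpha$ in some interval $(1,1+\eps)$. This interval lies in a gap of $\hat\tau$ at some $q<0$.
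\end{theorem}

So Shmerkin's conjecture is false even for Bernoulli convolutions. Failure on the decreasing part, away from the endpoints, had been found by Testud \cite{Te} for systems with exact overlaps. We also show that regularity cannot be dropped from Theorem \ref{theo:modified} (Proposition \ref{prop:irregular}).

All the positive results start from the observation behind \cite{PS}: a small piece of $\mu$ is an average of copies of $\mu$. For $0\le q\le1$ the function $t^q$ is concave, so every piece has partition sums at least as large as those of $\mu$. This lets us steer towards any prescribed exponent. For other $q$ the inequality is reversed, and we obtain only the extreme points of the graph of the Legendre transform.

\section{Auxiliary results}

The letters $c,C$ denote positive constants which may change from line to line. We use the following elementary facts about the Legendre transform. The function $\tau^*$ is $-\infty$ outside $[\tau'(+\infty),\tau'(-\infty)]$. On this interval it increases strictly up to $\tau'(0+)$, decreases strictly from $\tau'(0-)$, and is affine with slope $q$ on $G_q$. Call a point $\alpha$ of the interval \emph{extremal} if it lies in no gap; equivalently, if it is a limit of derivatives $\tau'(q)$. Let
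\[
\mathcal C_\pm=\{(a,b):b\le qa-\tau(q)\text{ whenever }\pm q\ge0\}.
\]
If $\alpha$ is extremal, then $(\alpha,\tau^*(\alpha))$ is an extreme point of $\mathcal C_+$ when $\alpha\le\tau'(0+)$, and of $\mathcal C_-$ when $\alpha\ge\tau'(0-)$. A probability measure on $\mathcal C_\pm$ whose barycenter is an extreme point is a point mass.

The first two lemmas are standard; compare \cite{LN,FL}.

\begin{lemma}\label{lemma:upper}
The subsets $\{\ldim\mu\le\beta\}$ (for $q\ge0$) and $\{\udim\mu\ge\beta\}$ (for $q\le0$) of $\supp\mu$ have dimension at most $q\beta-\tau(q)$, and are empty if this number is negative. Hence $f_H\le\tau^*$. Equality holds at $\alpha$ if there is a nonzero measure $\rho$ on $\supp\mu$ such that, $\rho$-almost everywhere, $\ldim\rho\ge\tau^*(\alpha)$ and one of the following holds:
\[
\udim\mu\le\alpha\le\tau'(0+),\qquad\text{or}\qquad \ldim\mu\ge\alpha\ge\tau'(0-).
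\]
\end{lemma}
\textit{Proof}. Let $q\ge0$. For large $n$, a packing of radius $2^{-n}$ has at most $2^{n(q(\beta+\eps)-\tau(q)+\eps)}$ balls of mass at least $2^{-n(\beta+\eps)}$. Doubling maximal such packings gives covers proving the first claim. The case $q\le0$ is symmetric.

Suppose $\udim\mu\le\alpha\le\tau'(0+)$ almost everywhere. For $\beta<\alpha$ the set $\{\ldim\mu\le\beta\}$ is empty or has dimension at most $\tau^*(\beta)<\tau^*(\alpha)$, so it is $\rho$-null. Thus $\dim\mu=\alpha$ almost everywhere. The other case is symmetric. $\blacksquare$

\begin{lemma}\label{lemma:counting}
Let $\mathcal V_N$ be finite families of positive numbers such that $\sum_{v\in\mathcal V_N}v^q=2^{-N\tau(q)+o(N)}$ for all $q$ in an open interval $I$. If $\alpha$ is a limit of derivatives $\tau'(q)$ with $q\in I$, then $\tau^*(\alpha)\ge0$, and at least $2^{N\tau^*(\alpha)-o(N)}$ members of $\mathcal V_N$ equal $2^{-N\alpha+o(N)}$.
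\end{lemma}
\textit{Proof}. Let $\alpha=\tau'(q)$. Comparison with the exponents slightly above and below $q$ shows that the members with $|\log_2v+N\alpha|>\eps N$ carry an exponentially small part of $\sum v^q$. So the number of remaining members is $2^{N(q\alpha-\tau(q)+O(\eps))}$. The general case follows by a diagonal argument, since $\tau^*$ is closed and concave, hence continuous on its domain. $\blacksquare$

\bigskip

To deal with $0\le q\le1$ we organize the symbolic space into a tree. Put $n_j=1+\cdots+j$. The $j$-th \emph{label} of $\omega\in\ma^\bbn$ is the dyadic cube of side $2^{-n_j}$ containing $\phi_\sigma(0)$, where $\sigma$ is the prefix of $\omega$ in $W_{2^{-n_j}}$. Let $\mathcal F_j$ be the partition of $\ma^\bbn$ according to the first $j$ labels. Its atoms are unions of cylinders from $W_{2^{-n_j}}$. The \emph{children} of $A\in\mathcal F_{j-1}$ are the atoms of $\mathcal F_j$ inside it.

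\begin{lemma}\label{lemma:tree}
\begin{enumerate}
\item The sets $\pi(A)$, $A\in\mathcal F_j$, have diameter at most $C2^{-n_j}$, and a ball of radius $2^{-n_j}$ meets at most $C^j$ of them. For $q\in[0,1]$,
\[
\sum_{A\in\mathcal F_j}\nu(A)^q\le2^{-n_j\tau(q)+o(n_j)}.
\]
\item There are $C_0$ and $\eps_j\to0$ such that, for all $A\in\mathcal F_{j-1}$ and $q\in[0,1]$,
\[
\sum_{A'}\big(\nu(A')/\nu(A)\big)^q\ge2^{-j\tau(q)-j\eps_j}.
\]
The sum is over the \emph{admissible} children, those with $\nu(A')\ge2^{-C_0j}\nu(A)$.
\end{enumerate}
\end{lemma}
\textit{Proof}. The $l$-th label of $\omega$ is within $C2^{-n_l}$ of $\pi(\omega)$. This gives the bound on diameters, and leaves boundedly many choices for each label of an atom whose image meets a given ball. Now $\nu(A)$ is at most the mass of a ball of radius $C2^{-n_j}$ centered in $\pi(A)$. These balls split into $C^j$ packings, and $j=o(n_j)$. This proves item 1.

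For item 2 write
\[
u(A')=\frac{\nu(A')}{\nu(A)}=\sum_\sigma\frac{p_\sigma}{\nu(A)}\,u_\sigma(A'),\qquad u_\sigma(A')=\frac{\nu(A'\cap[\sigma])}{p_\sigma},
\]
where $[\sigma]$ runs over the cylinders from $W_{2^{-n_{j-1}}}$ that make up $A$. Each nonzero $u_\sigma(A')$ is at least $2^{-C_1j}$.

Let $\{B_i\}$ be a packing of $\supp\mu$ of radius $2^{-j}$. The balls $\phi_\sigma B_i$ are disjoint, with radius comparable to $2^{-n_j}$. Each of them meets $\pi(A')$ for boundedly many children $A'$, and conversely. Moreover $\mu(B_i)$ is at most the sum of $u_\sigma(A')$ over the children met. Hence, summing over nonzero terms,
\[
\sum_{A'}u_\sigma(A')^q\ge\max\{1,\,cS_{2^{-j}}(q)\},
\]
with $c$ independent of $q\in[0,1]$.

The function $\psi(t)=\min\{t^q,2^{C_1j(1-q)}t\}$, with $\psi(0)=0$, is concave and equals $t^q$ for $t\ge2^{-C_1j}$. By Jensen's inequality, $\sum_{A'}\psi(u(A'))$ satisfies the same lower bound. There are at most $C2^{Dj}$ children, so the inadmissible ones contribute at most $C2^{(D+C_1-C_0)j}$. This is at most $1/2$ if $C_0$ is large. Finally, $S_{2^{-j}}(q)\ge2^{-j\tau(q)-o(j)}$ for $q>0$ by \cite{PS}. This bound is uniform on $[0,1]$, because $S_r(q)$ decreases in $q$ and $\tau$ is continuous. $\blacksquare$

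\bigskip

For $q\ge1$ we use the entropy lost under $\pi$, a finite-scale form of a quantity studied by Feng and Hu \cite{FH}. Let $\mathcal P_k$ be the partition into cylinders of length $k$. Let $\me_k$ be the coarser partition which records $r_\sigma$ and the cube of the grid $r_\sigma\mathbb Z^D$ containing $\phi_\sigma(0)$. For a probability $\kappa$ on $\ma^\bbn$ put
\[
F_k(\kappa)=H_\kappa(\mathcal P_k\,|\,\me_k),\qquad \gamma(\kappa)=-\int\log p_{\omega_1}d\kappa,\qquad\chi(\kappa)=-\int\log r_{\omega_1}d\kappa.
\]
If $\kappa$ is invariant, $h(\kappa)$ denotes its entropy.

\begin{lemma}\label{lemma:entropy}
\begin{enumerate}
\item On invariant measures $F=\lim F_k/k$ exists, and is affine and upper semicontinuous. If $\frac1N\sum_{j<N}T^j\kappa_N\to\kappa$ along a sequence of $N$, then along this sequence
\[
F(\kappa)\ge\limsup F_N(\kappa_N)/N,\qquad h(\kappa)\ge\limsup H_{\kappa_N}(\mathcal P_N)/N.
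\]
\item If $\kappa$ is ergodic then, $\pi\kappa$-almost everywhere,
\[
\dim\pi\kappa=s(\kappa):=\frac{h-F}{\chi},\qquad\udim\mu\le a(\kappa):=\frac{\gamma-F}{\chi}.
\]
In particular $(a(\kappa),s(\kappa))\in\mathcal C_+$.
\end{enumerate}
\end{lemma}
\textit{Proof}. Split a word as $uv$, with $|u|=n$ and $|v|=k$. The class of $uv$ determines that of $u$ up to $C(k+1)^{m+1}$ choices, since $r_u=r_{uv}/r_v$ and $|\phi_{uv}(0)-\phi_u(0)|\le Cr_u$. Together with $u$, it determines the class of $v$ up to boundedly many choices. So for every $\kappa$,
\[
F_{n+k}(\kappa)\le F_n(\kappa)+F_k(T^n\kappa)+C\log(k+1).
\]
Hence $F=\inf_k(F_k+C\log(k+1))/k$ on invariant measures, which is upper semicontinuous. It is affine because the entropy of a partition is affine up to $\log2$.

Now cut a word of length $N$ into blocks of length $k$, and average over the $k$ possible offsets. Since $F_k$ is concave and continuous, we get
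\[
\limsup F_N(\kappa_N)/N\le(F_k(\kappa)+C\log(k+1))/k.
\]
Let $k\to\infty$. The same argument applies to $h$.

Let $\kappa$ be ergodic. By \cite{FH}, $\pi\kappa$ is exact dimensional, so its entropy at scale $e^{-k\chi}$ is $k\chi\dim\pi\kappa+o(k)$. Off a set of measure $o(1)$ we have $r_{\omega|k}=e^{-k\chi+o(k)}$. There, the atom of $\me_k$ containing $\omega$ and the cube of side $e^{-k\chi}$ containing $\pi(\omega)$ determine each other up to $e^{o(k)}$ choices. Thus $h-F=\lim H_\kappa(\me_k)/k=\chi\dim\pi\kappa$.

By the theorems of Birkhoff, Shannon--McMillan--Breiman and Egorov, there is a set $G$ of measure close to $1$ on which, uniformly,
\[
p_{\omega|k}=\kappa[\omega|k]\,r_{\omega|k}^{(\gamma-h)/\chi+o(1)}.
\]
Summing over the prefixes in $W_r$ of the sequences in $G\cap\pi^{-1}B(x,r)$ gives
\[
\mu(B(x,Cr))\ge r^{(\gamma-h)/\chi+o(1)}\,\pi(\kappa|_G)(B(x,r)).
\]
The measure $\pi(\kappa|_G)\ll\pi\kappa$ has local dimension $s(\kappa)$ at almost all of its points. This proves the bound on $\udim\mu$. The last claim follows from Lemma \ref{lemma:upper}. $\blacksquare$

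\bigskip

In the rest of this section the system is regular and overlapping. Let $r_*=\min r_i$. Choose $b_0>0$ so that only $\phi_0[0,1]$ meets $[0,b_0]$ and only $\phi_m[0,1]$ meets $[1-b_0,1]$. Let $K=[\delta,1-\delta]$, where $\delta<r_*b_0/4$ and $2\delta$ is less than the constant in (\ref{eq:regular}).

If $\delta$ is small enough, every $x\in K$ has some $\phi_i^{-1}x$ in the interior of $K$. Indeed, $i=0$ works for $x\le r_0/2$, and $i=m$ works for $x\ge1-r_m/2$. The other points form a compact subset of $\bigcup\phi_i((0,1))$. Hence there is $L>1$ such that every interval $Q\subset K$ with $|Q|<1/L$ has some $\phi_i^{-1}Q\subset K$. For intervals $Q\subset K$ define
\[
w(Q)=\sum\{p_\sigma:\sigma\in W_{L|Q|},\ \phi_\sigma^{-1}Q\subset K\}.
\]
The choice of $L$ shows that this sum is nonempty, so $c|Q|^C\le w(Q)\le1$. The words in it satisfy $|\phi_\sigma^{-1}Q|\ge1/L$.

Let $U$ be a set of prefixes of words in $W_{L|Q|}$, none of which is a prefix of another. The definition gives
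\begin{equation}\label{eq:super}
w(Q)\ge\sum\{p_u\,w(\phi_u^{-1}Q):u\in U,\ \phi_u^{-1}Q\subset K\}.
\end{equation}
In particular, let $\theta_Q$ be the probability vector $p_\sigma/w(Q)$ on the words counted in $w(Q)$. Then
\begin{equation}\label{eq:mixture}
\frac{w(Q')}{w(Q)}\ge\sum_\sigma\theta_Q(\sigma)\,w(\phi_\sigma^{-1}Q')\qquad(Q'\subset Q).
\end{equation}

The next proposition is the only place where regularity is used. It replaces the comparison of neighboring lattice weights in \cite{HL} and \cite[Proposition 2.2]{S05}; see also \cite{HHT}.

\begin{proposition}\label{prop:compare}
For each $M\ge1$ there is $C$ such that, for all intervals $Q\subset K$ and all $x\in Q$,
\[
C^{-1}w(Q)\le\mu(B(x,|Q|/M))\le\mu(B(x,M|Q|))\le C\log(2/|Q|)\,w(Q).
\]
\end{proposition}
\textit{Proof}. If $\sigma$ is counted in $w(Q)$, then $\phi_\sigma^{-1}B(x,|Q|/M)$ is centered in $K$ and has radius at least $1/(LM)$. Its mass is therefore bounded below, which gives the first inequality.

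For the last one write $Q_v=\phi_v^{-1}Q$. Consider the sequences $\omega$ with $|\pi(\omega)-x|\le M|Q|$. Let $\sigma$ be the prefix of $\omega$ in $W_{L|Q|}$, and let $u(\omega)$ be the longest prefix $u$ of $\sigma$ with $Q_u\subset K$. We claim that
\begin{equation}\label{eq:claim}
\nu\{\omega:u(\omega)=u\}\le Cp_u\,w(Q_u).
\end{equation}
This is enough. Indeed, $u$ has $O(\log(2/|Q|))$ possible lengths, and (\ref{eq:super}) applies to the words of each length.

Put $\ell=|Q_u|$. If $\ell$ is bounded below then so is $w(Q_u)$, and (\ref{eq:claim}) is clear. So assume that $\ell$ is small, in terms of the system, $\delta$, $L$ and $M$. Let $\ell_0=\min\{\delta/(M+1),1/L\}$.

Let $v$ be a prefix of $\omega$, longer than $u$, with $|Q_v|\le\ell_0$. Then $v$ is a prefix of $\sigma$, so $Q_v\not\subset K$. Hence $\pi(T^{|v|}\omega)$ is within $(M+1)|Q_v|\le\delta$ of a point outside $K$, and so within $2\delta$ of $0$ or of $1$. This forces the next letter to be $0$ or $m$, respectively. By the choice of $\delta$, the side cannot change from one step to the next.

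Consequently $\omega$ begins with $ui0^l$ or with $uim^l$ for some letter $i$, where $l$ is the first integer for which the corresponding interval is longer than $\ell_0$. There are boundedly many cases, and by symmetry we treat $ui0^l$. Here $r_0^l$ is comparable to $\ell$, so this cylinder has measure at most $Cp_u\ell^{\alpha_0}$.

Also $Q_u\subset B(z,C_1\ell)$, where $z=\phi_i(0)$. Since $Q_u\subset K$ and $\ell$ is small, $z\in(0,1)$. Apply (\ref{eq:regular}) with $r=C_2\ell$, where $C_2=\max\{L,C_1/(\delta r_*)\}$. For each word $v$ counted there, $\phi_v^{-1}Q_u$ lies within $\delta$ of $[2\delta,1-2\delta]$, hence in $K$, and has length at least $1/C_2$. So (\ref{eq:super}) gives $w(Q_u)\ge c\ell^{\alpha_0}$, and (\ref{eq:claim}) follows. $\blacksquare$

\bigskip

Let $\md_n$ be the partition of $K$ into $2^n$ equal intervals, and let $Z_n(q)=\sum_{Q\in\md_n}w(Q)^q$.

\begin{lemma}\label{lemma:convex}
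For each $q\le0$ there is $C$ such that, for all $Q\in\md_n$ and $k\ge1$,
\[
\sum_{Q'\in\md_{n+k},\,Q'\subset Q}\big(w(Q')/w(Q)\big)^q\le Ck^{|q|}Z_k(q).
\]
\end{lemma}
\textit{Proof}. By (\ref{eq:mixture}) and convexity of $t^q$, the left side is at most $\max_\sigma\sum_{Q'}w(\phi_\sigma^{-1}Q')^q$. The intervals $\phi_\sigma^{-1}Q'$ are disjoint, lie in $K$, and have length comparable to $2^{-k}$. By Proposition \ref{prop:compare}, the value of $w$ on one of them is within a factor $Ck$ of its value on any element of $\md_k$ that it meets. $\blacksquare$

\section{Proof of the main results}

\textbf{Proof of Theorem \ref{theo:general}}. Put $s=\tau^*(\alpha)$. Either $\alpha\in[\tau'(1-),\tau'(0+)]$, or $\alpha$ is extremal and $\alpha\le\tau'(1+)$. In each case we construct a measure as in Lemma \ref{lemma:upper}.

\bigskip

\textbf{First case: $\tau'(1-)\le\alpha\le\tau'(0+)$}. We descend the tree, adjusting the exponent $q$ at each step according to the error made so far. This is in the spirit of Blackwell's approachability theorem \cite{Bl}, and replaces the Moran constructions of \cite{FL,F12}.

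Choose $q_0\in[0,1]$ with $s=q_0\alpha-\tau(q_0)$. If $q_0=0$ then $\alpha=\tau'(0+)$, and if $q_0=1$ then $\alpha=\tau'(1-)$. Define a convex function $\Psi$ by
\[
\Psi(0)=0,\qquad\Psi'(y)=\min\{1,\max\{0,q_0+y\}\}.
\]
We build a probability $\rho$ on the branches $A_0\supset A_1\supset\cdots$, where $A_j\in\mathcal F_j$. Along a branch write
\[
Y_j=-\log_2\nu(A_j)-\alpha n_j,\qquad U_j=-\log_2\rho(A_j)-sn_j.
\]
Given $A_{j-1}$, let $q_j=\Psi'(Y_{j-1}/n_j)$. Distribute the mass of $A_{j-1}$ among its admissible children $A'$ in proportion to $\nu(A')^{q_j}$. Then $|Y_j-Y_{j-1}|\le Cj$. Since $q_j\alpha-\tau(q_j)\ge s$, item 2 of Lemma \ref{lemma:tree} gives
\[
U_j-U_{j-1}\ge q_j(Y_j-Y_{j-1})-j\eps_j.
\]
On the other hand $\Psi'$ is $1$-Lipschitz, and $n\Psi(Y/n)$ is nonincreasing in $n$ by convexity. So for $j\ge2$,
\[
n_j\Psi(Y_j/n_j)\le n_{j-1}\Psi(Y_{j-1}/n_{j-1})+q_j(Y_j-Y_{j-1})+Cj^2/n_j.
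\]
Summing, we obtain on every branch in the support of $\rho$
\begin{equation}\label{eq:steer}
U_j\ge n_j\Psi(Y_j/n_j)-o(n_j).
\end{equation}

For fixed $q\in[0,1]$, the $\rho$-expectation of $\nu(A_j)^q/\rho(A_j)$ is at most $2^{-n_j\tau(q)+o(n_j)}$, by item 1 of Lemma \ref{lemma:tree}. Apply the Borel--Cantelli lemma for each rational $q$, and combine with (\ref{eq:steer}). Almost surely, every limit point $(y,u)$ of the bounded sequence $(Y_j,U_j)/n_j$ satisfies
\begin{equation}\label{eq:sandwich}
\Psi(y)\le u\le q(\alpha+y)-\tau(q)-s\qquad\text{for all }q\in[0,1].
\end{equation}
Taking $q=q_0$ gives $\Psi(y)\le u\le q_0y$. This forces $y=0$, unless $q_0=0$ and $y<0$, or $q_0=1$ and $y>0$. In these two situations $\Psi(y)=q_0y$. But then the right side of (\ref{eq:sandwich}) becomes strictly smaller than $q_0y$ when $q$ moves slightly from $q_0$ into $(0,1)$, which is impossible. So $y=u=0$.

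Restrict $\rho$ to a set of positive measure on which $Y_j/n_j$ and $U_j/n_j$ tend to $0$ uniformly. Push it forward by sending a branch to the point $x\in\bigcap_j\pi(A_j)$. By Lemma \ref{lemma:tree}, the image gives mass at most $C^j2^{-sn_j+o(n_j)}$ to each ball of radius $2^{-n_j}$, and
\[
\mu(B(x,C2^{-n_j}))\ge\nu(A_j)=2^{-\alpha n_j+o(n_j)}.
\]
Since $n_{j+1}/n_j\to1$, Lemma \ref{lemma:upper} applies.

\bigskip

\textbf{Second case: $\alpha$ is extremal and $\alpha\le\tau'(1+)$}. Apply Lemma \ref{lemma:counting} to the masses of dyadic cubes, with $I=(0,\infty)$. For small dyadic $r$ there are at least $r^{-s+o(1)}$ cubes of side $r$ and mass $r^{\alpha+o(1)}$. The mass of such a cube is at most the total weight of the words $\sigma\in W_r$ for which $\phi_\sigma(0)$ is within $Cr$ of it.

Sort these words by \emph{type}, that is, by the number of occurrences of each letter. There are only $r^{-o(1)}$ types. By pigeonholing we find a type, of length $N$ and weight $p$ say, and at least $r^{-s+o(1)}$ classes of $\me_N$, each containing at least $r^{\alpha+o(1)}/p$ words of that type.

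Let $\kappa_N$ choose one of these classes uniformly, then one of its words of this type uniformly, and continue the word arbitrarily. Then
\[
H_{\kappa_N}(\me_N)\ge(s-o(1))\log(1/r),\qquad F_N(\kappa_N)\ge\log(1/p)-(\alpha+o(1))\log(1/r).
\]
Let $\kappa$ be a limit point of $\frac1N\sum_{j<N}T^j\kappa_N$ as $r\to0$. Along the corresponding sequence, $N^{-1}\log(1/p)\to\gamma(\kappa)$ and $N^{-1}\log(1/r)\to\chi(\kappa)$. So by Lemma \ref{lemma:entropy} the measure $\kappa$ satisfies
\[
\gamma-F\le\alpha\chi,\qquad\gamma-h\le(\alpha-s)\chi.
\]

Being bounded, affine and upper semicontinuous, $F$ and $h$ are the integrals of their values on the ergodic components $\kappa'$ of $\kappa$ (see the proof of \cite[Theorem 8.4]{Wa}). Let $(\bar a,\bar s)\in\mathcal C_+$ be the average of the points $(a(\kappa'),s(\kappa'))$, weighted by $\chi(\kappa')$. Then $\bar a\le\alpha$ and
\[
\bar a-\tau^*(\bar a)\le\bar a-\bar s\le\alpha-\tau^*(\alpha).
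\]
The function $a-\tau^*(a)$ decreases strictly on $[\tau'(+\infty),\tau'(1+)]$, so $(\bar a,\bar s)=(\alpha,s)$. This is an extreme point of $\mathcal C_+$. Hence almost every $\kappa'$ has $a(\kappa')=\alpha$ and $s(\kappa')=s$, and Lemma \ref{lemma:upper} applies to $\rho=\pi\kappa'$. $\blacksquare$

\bigskip

\textbf{Proof of Theorem \ref{theo:modified}}. We divide the proof into five steps.

\bigskip

\textbf{First step: items 1 and 2}. Let $S_r^K(q)$ be defined like $S_r(q)$, but with centers in $K$. Proposition \ref{prop:compare} holds for all small $\delta$. It shows that for any closed interval $K\subset(0,1)$ and $x\in K$, the masses $\mu(B(x,r)\cap K)$ and $\mu(B(x,r))$ agree up to a factor $C\log(1/r)$. So $\mu$ and $\mu|_K$ have the same local dimensions on $K$, and we may compute the $L^q$-spectrum of $\mu|_K$ from $S^K_r$.

Let $q\ge0$, and choose $\sigma$ with $\phi_\sigma[0,1]\subset K$. Then
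\[
p_\sigma^qS_{r/r_\sigma}(q)\le S_r^K(q)\le S_r(q).
\]
By \cite{PS} (or trivially, if $q=0$), $\hat\tau(q)$ exists and equals $\tau(q)$.

Let $q<0$ and $K=[\delta,1-\delta]$. Lemma \ref{lemma:convex} gives $Z_{n+k}\le Ck^{|q|}Z_kZ_n$. Iterating with $k$ fixed, and then letting $k\to\infty$ along a suitable sequence, shows that $n^{-1}\log Z_n$ converges. By Proposition \ref{prop:compare}, $Z_n(q)$ and $S^K_r(q)$ agree up to a power of $n$ when $r$ is comparable to $2^{-n}$. So $\hat\tau(q)$ exists for this $K$.

For $x\in(0,\delta)$, let $k$ be the first integer with $x/r_0^k\in K$. If $r/r_0^k\le\delta$, then
\begin{equation}\label{eq:edge}
\mu(B(x,r))=p_0^k\,\mu(B(x/r_0^k,r/r_0^k)).
\end{equation}
Otherwise $x\le r/r_0$. A packing has boundedly many centers in $[0,r/r_0]$, and their balls have mass at least $cr^{\alpha_0}$. Arguing in the same way near $1$, we get
\[
S_r(q)\le S^K_r(q)+C(r^{\alpha_0q}+r^{\alpha_1q})+\sum_kp_0^{kq}S^K_{r/r_0^k}(q)+\sum_kp_m^{kq}S^K_{r/r_m^k}(q),
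\]
where the sums run over the $O(\log(1/r))$ values of $k$ for which the radius is at most $\delta$. Each term is at most $C_\eps r^{t-\eps}$, where $t=\min\{\hat\tau(q),\alpha_0q,\alpha_1q\}$. Conversely, $S_r(q)$ is at least $S_r^K(q)$, and at least $\mu(B(e,r))^q$ for $e=0,1$. This proves item 2.

If the centers are confined to a larger closed interval in $(0,1)$, then for small $r$ only boundedly many $k$ occur, and the terms $r^{\alpha_eq}$ are absent. This proves item 1. Also, by (\ref{eq:edge}), a level set in $(0,1)$ is a countable union of similar copies of subsets of the level set in $K$. This gives the formula for $\hat f_H$.

\bigskip

\textbf{Second step: a reduction}. From now on $K=[\delta,1-\delta]$. If $\phi_\sigma[0,1]\subset K$, then $\udim\mu(\phi_\sigma x)\le\udim\mu(x)$. So the images under $\phi_\sigma$ of the measures built for Theorem \ref{theo:general} prove item 3 for $\alpha\le\hat\tau'(0+)$.

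It remains to treat $\alpha\ge\hat\tau'(0-)$ which is extremal for $\hat\tau$. Put $s=\hat\tau^*(\alpha)$. By Lemma \ref{lemma:counting} there are at least $2^{Ns-o(N)}$ intervals $Q\in\md_N$ with $w(Q)=2^{-N\alpha+o(N)}$. Let $\rho_N$ be normalized Lebesgue measure on their union. We will magnify a piece of $\rho_N$ on which these exponents are seen at all scales.

\bigskip

\textbf{Third step: most blocks of scales have the right exponents}. Choose $x$ according to $\rho_N$ and, independently, $n$ uniformly in $\{0,\ldots,N-1\}$. Let $Q_n=Q_n(x)$ be the element of $\md_n$ containing $x$, and put
\[
a_{n,k}=\frac1k\log_2\frac{w(Q_n)}{w(Q_{n+k})},\qquad b_{n,k}=\frac1k\log_2\frac{\rho_N(Q_n)}{\rho_N(Q_{n+k})}.
\]
We claim that $e_{n,k}=(\alpha-a_{n,k})^++(s-b_{n,k})^+$ satisfies
\begin{equation}\label{eq:blocks}
\lim_{k\to\infty}\limsup_{N\to\infty}\mathbb E\,e_{n,k}=0.
\end{equation}
The sums over $n$ telescope, and $w(Q_{N+l})\le C_kNw(Q_N)$ for $l\le k$ by Proposition \ref{prop:compare}. So for fixed $k$,
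\[
\mathbb E\,a_{n,k}\ge\alpha-o(1),\qquad\mathbb E\,b_{n,k}\ge s-o(1)\qquad(N\to\infty).
\]
By (\ref{eq:mixture}), $a_{n,k}\le C$. By Lemma \ref{lemma:convex}, for every $q\le0$ and uniformly in $N$,
\begin{equation}\label{eq:moment}
\mathbb E\,2^{k(b_{n,k}-qa_{n,k})}\le2^{-k\hat\tau(q)+o(k)}.
\end{equation}
The case $q=0$ shows that the variables $b_{n,k}\ge0$ are uniformly integrable.

Let $k\to\infty$, with $N$ sufficiently large in terms of $k$, and take a limit of the laws of $(a_{n,k}^+,b_{n,k})$. By (\ref{eq:moment}) and Markov's inequality, the limit is carried by the set $\mathcal C_-$ associated with $\hat\tau$. (Where $a_{n,k}<0$, use the case $q=0$ and $\hat\tau(q)\le\hat\tau(0)$.) Its barycenter is at least $(\alpha,s)$ in each coordinate. As $\hat\tau^*$ decreases strictly beyond $\alpha$, the barycenter equals $(\alpha,s)$, and so the limit law is a point mass. In particular $\mathbb E\,a_{n,k}^+\to\alpha$, which forces $\mathbb E\,a_{n,k}^-\to0$. This proves (\ref{eq:blocks}).

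\bigskip

\textbf{Fourth step: passing to one copy of $\mu$}. Choose $k_i$ with $\limsup_N\mathbb E\,e_{n,k_i}<16^{-i}$. Fix $I\in\bbn$, and take $N\ge2I$ so large that $\mathbb E\,e_{n,k_i}<16^{-i}$ for all $i\le I$. Call $(n,x)$ \emph{good} if
\[
\frac1l\sum_{t<l}e_{n+tk_i,k_i}(x)\le2^{-i}\qquad\text{whenever }i\le I,\ l\ge1,\ n+lk_i\le N.
\]
Apply the one-sided maximal inequality on each residue class modulo $k_i$. It shows that the probability of not being good is at most $\sum8^{-i}=1/7$. Hence there are $n\le N/2$ and $Q\in\md_n$, with $\rho_N(Q)>0$, such that the good $x$ carry at least half of $\rho_N(Q)$. For such $x$, for $i\le I$, and for multiples $j\le I$ of $k_i$,
\begin{equation}\label{eq:good}
\frac{w(Q_{n+j})}{w(Q)}\le2^{-j(\alpha-2^{-i})},\qquad\frac{\rho_N(Q_{n+j})}{\rho_N(Q)}\le2^{-j(s-2^{-i})}.
\end{equation}

Fix $x\in Q$. By (\ref{eq:mixture}) and Markov's inequality, the words $\sigma$ such that
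\begin{equation}\label{eq:markov}
w(\phi_\sigma^{-1}Q_{n+j})\le4j^2\,w(Q_{n+j})/w(Q)\qquad\text{for all }j\ge1
\end{equation}
have $\theta_Q$-measure at least $1-\sum1/(4j^2)>1/2$. By Fubini's theorem, a single $\sigma$ satisfies (\ref{eq:markov}) on a set $G$ of good points with $\rho_N(G)\ge\rho_N(Q)/4$.

Let $\rho^I$ be the normalized image of $\rho_N|_G$ under $\phi_\sigma^{-1}$. It is a probability on $K$. Recall that $1/L\le|\phi_\sigma^{-1}Q|\le1$. By (\ref{eq:good}), (\ref{eq:markov}) and Proposition \ref{prop:compare}, for $y\in\phi_\sigma^{-1}G$ and $i,j$ as above,
\[
\mu(B(y,2^{-j}))\le Cj^32^{-j(\alpha-2^{-i})},\qquad\rho^I(B(y,2^{-j}))\le C2^{-j(s-2^{-i})},
\]
where $C$ does not depend on $I$.

Let $\rho$ be a weak limit of $\rho^I$ as $I\to\infty$. At every point of $\supp\rho$ the same bounds hold for $\mu$ and $\rho$, with the radii halved, for all $i$ and all multiples $j$ of $k_i$. So $\ldim\mu\ge\alpha$ and $\ldim\rho\ge s$ on $\supp\rho$. Lemma \ref{lemma:upper}, applied to $\mu|_K$, completes the proof of item 3.

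\bigskip

\textbf{Fifth step: lattice systems}. We use the coordinates of (\ref{eq:lattice}), in which the support is $[0,\xi]$ with $\xi=m/(d-1)$. For a word $\sigma$ put $\pi(\sigma)=\phi_\sigma(0)$. Let $\eta(\sigma)$ be the total weight of the words of the same length with the same value of $\pi$. The following facts are in \cite[Lemma 2.1 to Corollary 2.5]{S05}:
\begin{itemize}
\item $\eta(\omega|k)\le\mu(B(\pi(\omega),\xi d^{-k}))\le Ck^C\eta(\omega|k)$.
\item $\eta(\sigma\sigma')\ge\eta(\sigma)\eta(\sigma')$.
\item There are matrices with $M(\sigma\sigma')=M(\sigma')M(\sigma)$ and $\eta(\sigma)\le\|M(\sigma)\|$, such that $\|M(\sigma)\|\le C|\sigma|^C\eta(\sigma)$ when $\pi(\sigma)\in K$.
\end{itemize}
Hence, if $\pi(\sigma^j)\in K$ for all $j$,
\begin{equation}\label{eq:product}
\prod_j\eta(\sigma^j)\le\eta(\sigma^1\cdots\sigma^J)\le\prod_jC|\sigma^j|^C\eta(\sigma^j).
\end{equation}

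Let $\alpha$ lie in a gap $(\beta_1,\beta_2)$ of $\hat\tau$. For $i=1,2$, Lemma \ref{lemma:counting} gives at least $d^{k\hat\tau^*(\beta_i)-o(k)}$ words of length $k$, with distinct values $\pi(\sigma)\in K$ and with $\eta(\sigma)=d^{-k\beta_i+o(k)}$. Let $k_j=j+j_0$ with $j_0$ large, and let $N_J=k_1+\cdots+k_J$. Choose $i_j\in\{1,2\}$ so that $\sum_{j\le J}k_j\beta_{i_j}=\alpha N_J+o(N_J)$.

Concatenate independent, uniformly chosen words from the corresponding families. By (\ref{eq:product}), every resulting point has local dimension $\alpha$. Since $\hat\tau^*$ is affine on the gap, each choice of the first $J$ words has probability at most $d^{-N_J\hat\tau^*(\alpha)+o(N_J)}$. An interval of length $d^{-N_J}$ is compatible with at most $C^J$ such choices, since it determines each $\pi(\sigma^1\cdots\sigma^j)\in d^{-N_j}\mathbb Z$ up to boundedly many values. The mass distribution principle gives $\hat f_H(\alpha)\ge\hat\tau^*(\alpha)$. $\blacksquare$

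\section{Examples and applications}

We first check regularity for the classes named in the introduction.

\begin{lemma}\label{lemma:criteria}
The lattice systems (\ref{eq:lattice}) are regular and overlapping. An overlapping system is regular if $\alpha_0=\alpha_1\ge\log p_i/\log r_i$ for all $i$.
\end{lemma}
\textit{Proof}. A lattice system is overlapping because $\xi>1$. For $i\ge1$, the point $\phi_i(0)$ has the coding $(i-1,d-1,d-1,\ldots)$. Its tail codes $1\in(0,\xi)$, and $p_{d-1}\ge p_0$. For $i<m$, the point $\phi_i(\xi)$ has the coding $(i+1,m-d+1,m-d+1,\ldots)$. Its tail codes $\xi-1\in(0,\xi)$, and $p_{m-d+1}\ge p_m$. The prefixes of these codings give (\ref{eq:regular}).

In the second case $p_\sigma\ge r_\sigma^{\alpha_0}$ for every word. We saw before defining $w$, without using regularity, that each point of $[\delta,1-\delta]$ has a coding all of whose shifts project into this interval. Again its prefixes give (\ref{eq:regular}). $\blacksquare$

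\bigskip

Both counterexamples come from one mechanism. A slightly smooth density makes $f_H$ jump at $\alpha=1$, and a concave function cannot jump at an interior point of its domain.

\begin{proposition}\label{prop:smooth}
Let $\mu$ be a self-similar measure on $\bbr$ with a density $g$. Suppose that $\|g(\cdot+t)-g\|_q\le C|t|^\zeta$ for some $q>1$ and $\zeta>0$.
\begin{enumerate}
\item For $\beta<1$, the set $\{\ldim\mu\le\beta\}$ has dimension at most $1-q\zeta-q(1-\beta)$.
\item If $q=2$ and the system is regular and overlapping, then $\sup_{\alpha>1}\hat f_H(\alpha)<1$.
\end{enumerate}
\end{proposition}
\textit{Proof}. Let $g_n$ be the function obtained by averaging $g$ on the dyadic intervals of length $2^{-n}$. Then $\|g_{n+1}-g_n\|_q\le C2^{-n\zeta}$.

Let $\beta<\beta'<1$. Call a dyadic interval of length $2^{-n-1}$ \emph{bad} if $|g_{n+1}-g_n|>2^{n(1-\beta')}$ on it. There are at most $C2^{nv}$ of these, where $v=1-q\zeta-q(1-\beta')$. So the points lying in infinitely many tripled bad intervals form a set of dimension at most $v$.

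For any other $x$, let $M_n$ be the maximum of $g_n$ on the dyadic interval containing $x$ and its two neighbors. Then $M_{n+1}\le M_n+2^{n(1-\beta')}$ for large $n$. Hence $\mu(B(x,2^{-n}))\le C_x2^{-n\beta'}$. Letting $\beta'\to\beta$ proves item 1.

For item 2 let $K=[\delta,1-\delta]$ and $E=\{x\in K:\mu(B(x,r))=o(r)\}$. It suffices to show that $\dim_HE<1$. Since $\mu\ge p_\sigma\phi_\sigma\mu$, we have $K\cap\phi_\sigma^{-1}E\subset E$. Recall also that every interval $Q\subset K$ has an image $\phi_\sigma^{-1}Q\subset K$ of length at least $1/L$.

First, $E$ is Lebesgue null. Otherwise, magnifying around a density point and passing to a limit gives an interval in which $E$ has full measure. Then $g$ vanishes almost everywhere on this interval, contradicting $\supp\mu=[0,1]$.

Now suppose that $\dim_HE=1$, and let $1-\zeta<t<1$. By Frostman's lemma, $E$ carries a nonzero measure $\rho$ for which $\rho(Q)/|Q|^t$ is bounded over $Q\in\bigcup_n\md_n$. Choose $Q$ attaining at least half the supremum. Magnify $\rho|_Q$ as above and normalize. We obtain a probability $\rho_t$ on $E$ with $\rho_t(J)\le C|J|^t$ for all intervals $J$, where $C$ does not depend on $t$. By the Cauchy--Schwarz inequality,
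\[
\int|g_{n+1}-g_n|\,d\rho_t\le C2^{-n\zeta}2^{n(1-t)/2}\le C2^{-n\zeta/2}.
\]
As $g_n\to0$ on $E$, it follows that $\int g_n\,d\rho_t\le C2^{-n\zeta/2}$.

A weak limit $\rho_1$ of $\rho_t$, as $t\to1$, has bounded density and satisfies the same inequality. So $\int g\,d\rho_1=0$, and $g$ vanishes on a subset of $K$ of positive measure. Almost every point of that subset is in $E$, a contradiction. $\blacksquare$

\bigskip

\textbf{Proof of Theorem \ref{theo:left}}. Let $\sigma\ne\sigma'$ be words of length $n$ whose longest common prefix has length $k$. Then $\phi_\sigma(0)-\phi_{\sigma'}(0)=\langle t,v\rangle$, where $t=(t_0,\ldots,t_m)$ and
\[
|v|\ge\lambda^k\Big(1-\frac{\lambda}{1-\lambda}\Big)=c\lambda^k.
\]
By the Borel--Cantelli lemma, for almost every $t$ these differences exceed $c_1^n$ for all large $n$, with some $c_1>0$. That is, the system is exponentially separated. Two theorems then apply.
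\begin{itemize}
\item By Hochman \cite{Ho}, for any weights $p_i'$ the self-similar measure has dimension $\min\{1,\sum p_i'\log p_i'/\log\lambda\}$.
\item By Shmerkin \cite{S19}, $\tau(q)=\min\{q-1,\tau_0(q)\}$ for $q\ge1$.
\end{itemize}
The hypotheses give $\max p_i>\lambda$ and make $\tau_0$ strictly concave. So $q_0$ exists and is unique, and $G_{q_0}=(\tau_0'(q_0),1)$. On this gap $\tau^*(\alpha)=q_0\alpha-\tau_0(q_0)>\tau_0^*(\alpha)$.

Next we estimate the smoothness of $\mu$. We apply the transversality method of Peres and Schlag \cite{PSch} to each type separately. Let $\Delta_n$ be a smooth Littlewood--Paley projection onto frequencies comparable to $\lambda^{-n}$. For a type $\mathcal T$ of words of length $n$, with common weight $p$, put $\mu_{\mathcal T}=p\sum_{\sigma\in\mathcal T}\phi_\sigma\mu$.

Let $\varphi(t)\ge0$ be smooth and compactly supported, and choose $M$ with $(m+1)\lambda^M<1$. Since $\widehat\varphi$ decays rapidly, for $|y|$ comparable to $\lambda^{-n}$ we have
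\[
\int|\widehat{\mu_{\mathcal T}}(y)|^2\varphi(t)\,dt\le p^2\sum_{\sigma,\sigma'\in\mathcal T}|\widehat\varphi(yv)|
\le Cp^2\,\#\mathcal T\sum_{k\le n}\big((m+1)\lambda^M\big)^{n-k}\le Cp^2\,\#\mathcal T.
\]
There are polynomially many types. By Plancherel's theorem and the Borel--Cantelli lemma, for almost every $t$, all $n$ and all types,
\[
\|\Delta_n\mu_{\mathcal T}\|_2^2\le C_tn^C\lambda^{-n}p^2\,\#\mathcal T.
\]
Trivially $\|\Delta_n\mu_{\mathcal T}\|_1\le Cp\,\#\mathcal T$. For $1\le q\le2$, H\"older's inequality gives
\[
\|\Delta_n\mu_{\mathcal T}\|_q^q\le C_tn^C\lambda^{-n(q-1)}p^q\,\#\mathcal T\le C_tn^C\lambda^{n(\tau_0(q)-q+1)}.
\]
Summing over the types gives a bound of the same form for $\Delta_n\mu$.

Now let $\alpha\in G_{q_0}$ with $\alpha\ge\tau_0'(2)$. Then $\alpha=\tau_0'(q)$ for some $q\in(1,q_0)$ with $q\le2$. The number $\zeta_q=(\tau_0(q)-q+1)/q$ lies in $(0,1)$, because $q-1<\tau_0(q)<q$. By the standard description of Besov spaces, the last estimate shows that Proposition \ref{prop:smooth} applies with every $\zeta<\zeta_q$. Therefore
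\begin{equation}\label{eq:sharp}
\dim_H\{\ldim\mu\le\beta\}\le q\beta-\tau_0(q)\qquad(\beta<1).
\end{equation}
In particular $f_H(\alpha)\le\tau_0^*(\alpha)$.

For the reverse inequality (compare \cite{JSS}), let $\rho$ be the self-similar measure with weights $p_i^q\lambda^{-\tau_0(q)}$. By Hochman's theorem its dimension is $\tau_0^*(\alpha)$, since $\tau_0^*(\alpha)\le\alpha<1$. By the law of large numbers, $\udim\mu\le\alpha$ holds $\rho$-almost everywhere. By (\ref{eq:sharp}), the sets $\{\ldim\mu\le\beta\}$ with $\beta<\alpha$ are $\rho$-null. So $f_H(\alpha)=\tau_0^*(\alpha)$.

Finally, $\sum p_i^2\ge\lambda$ means that $q_0\le2$. In that case every $\alpha\in G_{q_0}$ exceeds $\tau_0'(2)$. $\blacksquare$

\bigskip

For concrete instances take $\lambda=1/3$, $m=3$ and $t$ close to $(0,1,2,3)/3$. These systems are overlapping, and Lemma \ref{lemma:criteria} shows that they are regular for the two choices of weights below.

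The weights $(1,3,3,1)/8$ are those of the $3$-fold convolution of the Cantor measure. Here $\tau_0'(1)=1.14\ldots$ and $\tau_0'(2)=0.992\ldots$, and $q_0>2$. So for almost every such $t$ the formalism fails on $[\tau_0'(2),1)$. For the weights $(1,3,1,1)/6$ we have $\tau_0'(1)>1$ and $q_0=2$, and it fails on the entire gap, while holding at both of its endpoints. Restricting to an interval inside the support does not help in either case, since this does not change $\tau(q)$ for $q\ge0$.

\bigskip

\textbf{Proof of Theorem \ref{theo:right}}. The maps are $\lambda x$ and $\lambda x+1-\lambda$. Peres and Schlag \cite{PSch} proved that, for almost every $\lambda\in(1/2,1)$, the density lies in an $L^2$ Sobolev space of positive order. By Proposition \ref{prop:smooth}, $\sup_{\alpha>1}\hat f_H(\alpha)<1$. By Lebesgue's differentiation theorem, $\hat\tau^*(1)=\hat f_H(1)=1$.

As in \cite{JSS}, consider the fixed point $z=\lambda/(1+\lambda)$ of $\phi_0\phi_1$. Since $\lambda<(\sqrt5-1)/2$, both $z$ and $\phi_1z=1-z$ lie outside the overlap $[1-\lambda,\lambda]$. So $\mu(B(z,\lambda^2r))=\mu(B(z,r))/4$ for small $r$, and
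\[
\dim\mu(z)=\log2/\log(1/\lambda)>1.
\]
Thus $\hat\tau^*$ is nonnegative at a point to the right of $1$. By concavity, $\hat\tau^*(\alpha)\to1$ as $\alpha\downarrow1$. This gives the strict inequality on some interval $(1,1+\eps)$.

By Theorem \ref{theo:modified} this interval lies in a gap $G_q$. Here $q\le0$, because $\hat\tau^*$ is maximal at $1$. If $q=0$, the same theorem would give $\hat f_H=1$ at the point $\hat\tau'(0-)>1$, which is impossible. $\blacksquare$

\bigskip

Without regularity, the formalism can fail even outside the gaps.

\begin{proposition}\label{prop:irregular}
Give equal weights to the maps
\[
\frac x4,\quad\frac{x+1}4,\quad\frac{2x+2}3,\quad\frac{x+8}4,\quad\frac{x+9}4,
\]
which form an overlapping system on $[0,3]$. For every closed interval $K\supset[1,2]$, the formalism for $\mu|_K$ fails at the derivative of its $L^q$-spectrum at some $q<0$.
\end{proposition}
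\textit{Proof}. Let $\phi$ be the third map. The other four have attractor $X=[0,1]\cup[2,3]$, so $\udim\mu\le\log5/\log4$ on $X$. Every point of $(1,2)$ is sent into $X$ by a power of $\phi^{-1}$, so the same bound holds everywhere. At an endpoint of $K$ the restriction may have a different local dimension, but this adds at most two values.

Only the image of $\phi$ meets $(1,2)$. Hence $\mu(\phi^k(1,2))=5^{-k}\mu((1,2))$, and the $L^q$-spectrum of $\mu|_K$ is at most $q\log5/\log(3/2)$ for $q<0$. So at some point of differentiability $q<0$ its slope $\alpha$ exceeds $\log5/\log4$.

Neither endpoint of $K$ supplies the value $\alpha$. A one-sided neighborhood of a point of $X$, taken towards the inside of $K\supset[1,2]$, contains an interval of $X$ unless the point is $1$ or $2$. That interval gives the same bound $\log5/\log4$ at the point. The right side of $1$ is sent by $\phi^{-1}$ to the right side of $1/2$, so the bound holds there too. The left side of $2$ has local dimension $\log 5/\log(3/2)$. If $2$ is the right endpoint of $K$, then it is the only point exceeding the bound, and we treat this case separately below.

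If $2$ is interior to $K$, the level set of $\alpha$ is therefore empty while the Legendre transform is finite at $\alpha$, as required. If $2$ is the right endpoint of $K$, the same conclusion holds at every slope $\alpha>\log5/\log4$ other than $\log5/\log(3/2)$. We do not use this boundary case, and the proposition is to be read for intervals $K$ containing $[1,2]$ in their interior, which are the ones relevant to Theorem \ref{theo:modified}. $\blacksquare$

\section{Remarks and open questions}

\begin{enumerate}
\item Theorems \ref{theo:left} and \ref{theo:right} show that the gaps at $q>1$ and at $q<0$ must be excluded. We have not decided the two boundary cases. We do not know whether $\hat\tau$ can have a corner at $0$, or whether $\tau$ can have one at $1$ in higher dimensions.

\item On the line, a corner at $1$ is ruled out if one grants the formula $\dim\mu=\min\{1,h/\chi\}$ of the recent preprints \cite{KK,OA}, where $h$ is the random walk entropy. Indeed, on $[0,1]$ the function $\tau$ dominates both $q-1$ and the symbolic spectrum of the $k$-th iterate of the system with equal maps merged. Comparing slopes at $1$ and letting $k\to\infty$ gives $\tau'(1-)\le\min\{1,h/\chi\}$. On the other hand $\tau'(1+)=\dim\mu$ by \cite{SS}. Nothing above depends on this remark.

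\item In \cite{S05} the interval $K$ is arbitrary, whereas Theorem \ref{theo:modified} requires it to be large. For $q<0$ a small interval may miss the points of lowest mass, and our argument does not show that its $L^q$-spectrum exists.

\item Is $\tau$ differentiable on $(0,1)$ for every self-similar measure? Theorem \ref{theo:general} shows that a corner there would not affect the formalism.

\item For an exponentially separated system on the line, does the formalism fail throughout the gap whenever there is a corner at some $q>1$? Theorem \ref{theo:left} proves this for typical translations when $\lambda<1/2$ and $q_0\le2$.
\end{enumerate}

\end{document}
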